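\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\x}{\times}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\SW}{SW}

\begin{document}

\title[Infinitely many Stein structures on a contractible $4$-manifold]
{A compact contractible $4$-manifold \\ with infinitely many Stein structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a contact homology $3$-sphere with infinitely many contractible Stein fillings that are all diffeomorphic, although no diffeomorphism between two of them restricts to a contactomorphism of the boundary. In particular they are not deformation equivalent, even as weak symplectic fillings. The same conclusion holds after boundary connected sum with an arbitrary Stein domain, so the phenomenon occurs in every homotopy type of compact Stein surface. The contractible examples are realized by smoothly isotopic strictly pseudoconvex domains in $\CC^2$.
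\end{abstract}

\maketitle

% =====================================================================
\section{Introduction}
% =====================================================================

Several finiteness properties that one might expect of the Stein fillings of a closed contact $3$-manifold are false. The fillings can have infinitely many homotopy types \cite{OSt}, even when the contact structure is planar \cite{Ba}. They can realize infinitely many smooth structures on one topological manifold \cite{AEMS, AY}. Baykur and Van Horn-Morris \cite{BV} showed that their Euler characteristics and signatures can be unbounded. In all of these families the fillings differ as smooth manifolds. We are interested in what happens once the smooth manifold is fixed.

Here there is some reason to expect finiteness. A closed $3$-manifold has only finitely many Stein fillable contact structures up to contactomorphism \cite{CGH, Ga}. Finite collections of Stein structures on one $4$-manifold have been distinguished by Chern classes \cite{LM} and, on contractible manifolds, by contact invariants \cite{KOU}. Recently Iida \cite{Ii} found a pair of non-symplectomorphic Stein structures on one $4$-manifold whose boundaries are contactomorphic. In high dimensions, on the other hand, McLean \cite{ML} found infinitely many Stein structures on a ball. The $4$-ball itself has only one up to deformation equivalence \cite[Chapter 16]{CE}, but we will see that other contractible $4$-manifolds have infinitely many.

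Let us call two Stein domains \emph{equivalent} if there is a diffeomorphism between them which restricts to a contactomorphism of their boundaries. This relation is deliberately coarse. By Gray's theorem, domains which are deformation equivalent as Stein domains, as Liouville domains, or as strong or weak symplectic fillings are equivalent in this sense.

\begin{theorem} \label{mainthm}
There is a compact contractible smooth $4$-manifold $C$ which carries infinitely many pairwise inequivalent Stein structures, all with contactomorphic boundaries.
\end{theorem}

These structures remain distinct after any Stein domain is added to them.

\begin{theorem} \label{thm2}
For every connected $4$-dimensional Stein domain $V$, the boundary connected sum $V \natural\, C$ carries infinitely many pairwise inequivalent Stein structures which are homotopic as almost complex structures and have contactomorphic boundaries.
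\end{theorem}

\noindent Thus no condition on the fundamental group, the intersection form and the Chern class that is met by some Stein domain can force finiteness. We note two consequences. The first refines the main theorem of \cite{BV}.

\begin{corollary} \label{large}
There are contact $3$-manifolds with Stein fillings of arbitrarily large Euler characteristic, each of which is diffeomorphic to infinitely many pairwise inequivalent Stein fillings of the same contact $3$-manifold.
\end{corollary}

\begin{corollary} \label{domains}
There are infinitely many compact, contractible, strictly pseudoconvex domains in $\CC^2$ which are smoothly isotopic and have contactomorphic boundaries, but are pairwise inequivalent. In particular, no two are isotopic through strictly pseudoconvex domains.
\end{corollary}

Our fillings $X_k$, $k\in\Z$, are made by gluing a fixed Stein cobordism to a surface bundle over the annulus, using the $k$-th power of a torus twist. Regluing of this kind is a familiar source of non-diffeomorphic fillings; see \cite{Ya, Oz}. Here the twisting torus can be moved smoothly through the $4$-manifold into its boundary, so the diffeomorphism type does not change. However, the resulting twist of the boundary does not preserve the contact structure. A three-dimensional phenomenon in the same spirit appears in Ghiggini's work on Legendrian curves in $T^3$ \cite{Gh}.

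Three further ideas are borrowed. A homology cobordism is used to reduce the symmetries of the boundary, as in the work of Akbulut and Ruberman \cite{AR}. Contactomorphisms are constrained by the free homotopy classes of Reeb orbits; compare \cite{BM}. Finally, twists are detected by embedding thickened figure-eight knot exteriors in a knot surgered elliptic surface, which is Gompf's construction of infinite order corks \cite{Go2}. (Teng \cite{Te} has shown that the simplest of those corks is Stein.)

Section~\ref{Prelim} collects the results we quote. In Section~\ref{Construct} we build the fillings $X_k$ and show that they are diffeomorphic. In Section~\ref{Boundary} we describe the contactomorphisms of their boundary up to finite index. In Section~\ref{Distinguish} we combine this description with Seiberg--Witten theory to prove the theorems.

% =====================================================================
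\section{Preliminaries} \label{Prelim}
% =====================================================================

Manifolds are smooth, compact and oriented, and corners are smoothed without comment. We write $I=[-1,1]$ and $S^1=\R/\Z$. By Eliashberg's theorem, a Weinstein domain has a Stein structure with the same contact boundary \cite{CE}, so we pass freely between the two.

\subsection{Spinal open books}

Let $X$ be a surface bundle over a surface, where the fiber and the base are connected and have non-empty boundary. Then $\p X$ carries a \emph{spinal open book}. Its \emph{paper} is the part lying over the boundary of the base, its \emph{pages} are the fibers there, and its \emph{spine} is the union of the boundaries of all fibers. A \emph{Giroux form} is a positive contact form $\alpha$ such that $d\alpha$ is positive on the interiors of the pages and the Reeb field is positively tangent to the circles making up the spine.

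\begin{theorem}[{\cite[Theorem 1.2 and the appendix by Lisi and Wendl]{BV}}] \label{spinal}
Any two Giroux forms define isotopic contact structures on $\p X$, and $X$ admits a Stein structure filling this contact structure.
\end{theorem}

\noindent In particular, a diffeomorphism of $\p X$ which is supported in the interior of the paper and preserves every page is isotopic to a contactomorphism.

\subsection{Invariant contact structures and round handles} \label{invariant}

Let $\alpha$ be a contact form invariant under a free circle action with generator $\p_t$. Its \emph{moment map} $p=\alpha(\p_t)$ is a function on the quotient surface, and $d\alpha(\p_t,\cdot)=-dp$. Hence the Reeb field preserves $p$, and it is tangent to the fibers precisely over the critical points of $p$. The zero set of $p$ is a regular level, called the \emph{dividing set}, and the fibers over it are Legendrian. By rescaling $\alpha$ we can replace $p$ with any function which has the same sign everywhere and has $0$ as a regular value.

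Over an annulus fibered by regular level circles of $p$, there are action-angle coordinates in which
\begin{equation} \label{normalform}
\alpha = p\,dt+q(p)\,d\theta, \qquad q-pq'>0 .
\end{equation}
The Reeb field is then a positive multiple of $\p_\theta-q'(p)\p_t$. A level torus on which $q'$ is rational and $q''\neq 0$ is a Morse--Bott torus of closed orbits.

Two disjoint Legendrian knots in the boundary of a possibly disconnected Weinstein domain can be joined by a \emph{round handle}. This is a neighborhood of $\{p=y=0,\ |x|\le 1\}$ in $T^*S^1\x\R^2$, with Liouville form $p\,dt+2y\,dx+x\,dy$, attached along $\{x=\pm1\}$. It decomposes into a Weinstein $1$-handle and a Weinstein $2$-handle; see \cite{Av}. Smoothly, the operation identifies tubular neighborhoods of the two knots, matching their contact framings.

The round handle is invariant under $\p_t$. Suppose that both knots are fibers over dividing sets of invariant regions. Their standard neighborhoods can be chosen equivariantly, by Moser's argument. The new boundary then contains an invariant region whose base is the connected sum of the two bases. Its dividing set is the connected sum of the two dividing sets.

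\subsection{Contact homology}

A contact form is \emph{hypertight} if it has no contractible closed Reeb orbit.

\begin{theorem}[Hutchings--Nelson \cite{HN}, Bourgeois \cite{Bo}] \label{CH}
Let $(Y,\xi)$ be a closed cooriented contact $3$-manifold with a hypertight contact form $\alpha$. For each free homotopy class $a$ there is a $\QQ$-vector space $CH(Y,\xi,a)$, independent of $\alpha$, with the following properties.
\begin{enumerate}
\item It vanishes if $\alpha$ has no closed Reeb orbit in the class $a$.
\item It is isomorphic to $H_*(S^1;\QQ)$ if $a$ is primitive and the closed orbits in the class $a$ form a single Morse--Bott torus.
\end{enumerate}
\end{theorem}

\noindent This is cylindrical contact homology. Its invariance, the splitting by homotopy classes and the extension to degenerate forms are in \cite[Section 1]{HN}. Part (2) is the standard Morse--Bott computation: the torus perturbs to two orbits, joined by two cylinders which cancel. See \cite{FHV} for the same use of it.

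\subsection{Seiberg--Witten invariants} \label{SWfacts}

For a closed $4$-manifold $Z$ with $H_1(Z)=0$ and $b^+>1$, we regard the Seiberg--Witten invariant as a Laurent polynomial $\SW_Z\in\Z[H_2(Z)]$. We write $\|\cdot\|$ for the sum of the absolute values of the coefficients of a Laurent polynomial, so that $\|\SW_Z\|$ is a diffeomorphism invariant. We need the following facts.

\begin{enumerate}
\item[(SW1)] Let $E(2)_K$ be obtained from the elliptic surface $E(2)$ by replacing a neighborhood of a regular fiber $T$ with $S^1\x (S^3\setminus\nu K)$, so that the longitude of the knot $K$ goes to the meridian of $T$. Then $E(2)_K$ is simply connected and $\SW_{E(2)_K}=\Delta_K(\tau)$, where $\Delta_K$ is the symmetrized Alexander polynomial and $\tau=\exp(2[T])$ \cite{FS}.
\item[(SW2)] The fiber sum of $Z_1$ and $Z_2$ along homologically essential fibers of cusp neighborhoods has invariant $\SW_{Z_1}\SW_{Z_2}\,(\tau^{1/2}-\tau^{-1/2})^2$ \cite[Section 2]{FS}, \cite{Ta2}.
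\item[(SW3)] Connected sum with an integral homology $4$-sphere does not change $\SW_Z$ \cite{KMT}.
\item[(SW4)] The number $\|\SW_Z\|$ is determined by $Z\# m(S^1\x S^3)$. Indeed, the invariant of the latter manifold, evaluated on a generator of $\Lambda^mH_1$, is $\pm\SW_Z$ \cite[Section 2]{OSz}.
\item[(SW5)] If $Z$ is symplectic, then $\SW_Z\neq0$ \cite{Ta1}.
\end{enumerate}

% =====================================================================
\section{Stein structures on a contractible $4$-manifold} \label{Construct}
% =====================================================================

\subsection{A surface bundle over the annulus} \label{bundle}

Let $D=[0,5]\x[-1,1]$, with coordinates $(x,y)$. Let $D_1,\dots,D_4$ be small disks centered at the points $(i,0)$, and let $\Sigma=D\setminus\bigcup\Int D_i$. Fix three round or rectangular simple closed curves in $\Int\Sigma$:
\begin{itemize}
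\item $\gamma_-\subset\{x<5/2\}$, enclosing $D_1$ and $D_2$;
\item $\gamma_+\subset\{x>5/2\}$, enclosing $D_3$ and $D_4$;
\item $c\subset\{3/2<x<7/2\}$, enclosing $D_2$ and $D_3$.
\end{itemize}
Let $H$ be the exterior of the figure-eight knot. It is hyperbolic, and it fibers over $S^1$ with punctured torus fibers. Set
\[ N=(S^1\x\Sigma)\cup H_1\cup H_2\cup H_3\cup H_4, \]
where $H_i$ is a copy of $H$ whose meridian is glued to $v=S^1\x\{pt\}$ and whose longitude is glued to $\p D_i$. Thus $N$ is the exterior of the connected sum of four figure-eight knots, with meridian $v$. The coordinate $t\in S^1$ extends to a fibration of $N$ with a genus four fiber $F\supset\Sigma$.

Consequently $I\x N$ is an $F$-bundle over the annulus. Its boundary is the union of eight copies of $H$ with $S^1\x S$, where
\[ S=\Sigma_+\cup (I\x\p D)\cup\Sigma_-, \qquad \Sigma_\pm=\{\pm1\}\x\Sigma . \]
Put $\Gamma=\{0\}\x\p D\subset S$. When we regard our three curves as lying in $S$, we always place $\gamma_+$ and $c$ in $\Sigma_+$, and $\gamma_-$ in $\Sigma_-$.

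We will use the following Giroux form $\alpha_0$. Choose a primitive $\lambda$ of an area form on $F$ which equals $r\,d\theta$ near each of the disjoint curves $\p D$, $\p D_i$ and $\gamma_\pm$. Here $\theta\in S^1$ runs along the curve and $r>0$ is the enclosed area. Extend $\lambda$ from a neighborhood of $S^1\x\Sigma$ to a $1$-form $\eta$ on $N$ with $d\eta>0$ on every fiber. For a large constant $\kappa$, set
\[ \alpha_0=\pm\kappa\,dt+\eta \quad\text{on } \{\pm1\}\x N . \]
On the remaining thickened torus set $\alpha_0=p\,dt+q\,d\theta$, where $(p,q)$ runs along an arc in $\{q>0\}$ joining the lines $p=\kappa$ and $p=-\kappa$ smoothly. We take this arc to be the graph of a function $q(p)$ on $(-\kappa,\kappa)$ which is constant on a closed interval around $0$ and has $q''<0$ elsewhere. The part where $q$ is constant is the spine.

By Theorem~\ref{spinal}, $I\x N$ is a Stein filling of $\ker\alpha_0$. On $S^1\x S$ the form $\alpha_0$ is invariant, with dividing set $\Gamma$.

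The same recipe, with one hole in place of four, makes $I\x H$ a Stein domain. Its boundary consists of two copies of $H$ joined by an invariant region over an annulus. The dividing set is the core of this annulus, and the fibers over it are Legendrian meridians of $H$.

\subsection{The fillings} \label{fillings}

The tori $T_\pm=S^1\x\gamma_\pm$ have thin neighborhoods $U_\pm\subset S^1\x\Sigma_\pm$ on which $\alpha_0=\pm\kappa\,dt+r\,d\theta$. After moving $\gamma_\pm$ slightly, we may assume that $r/\kappa$ is rational on $T_\pm$. Then $T_\pm$ is foliated by Legendrian circles; let $\Lambda_\pm$ be one of them. Its slope differs from that of $v$, because $\alpha_0(\p_t)\neq0$. Translation in the direction of $\Lambda_\pm$ is a free circle action on $U_\pm$ preserving $\alpha_0$. Its quotient is an annulus whose core is the dividing set.

Fix a point $x_0\in\Gamma$ with $x=0$. Let $W$ be the Weinstein cobordism on $\p(I\x N)$ given by the following three attachments.
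\begin{enumerate}
\item Join $S^1\x\{x_0\}$ by a round handle to the standard Legendrian unknot in the boundary of a $4$-ball. This amounts to attaching a $2$-handle $h$ along $v$ with framing $-1$ relative to the product framing.
\item Join $\Lambda_+$ by a round handle to a Legendrian meridian in the boundary of a copy of $I\x H$.
\item Do the same for $\Lambda_-$, with another copy of $I\x H$.
\end{enumerate}
Let $(Y,\xi)$ be the convex boundary of $W$.

Let $t_c$ be the Dehn twist along $c\subset\Sigma_+$. Let $\psi$ be the diffeomorphism of $\p(I\x N)$ equal to $\mathrm{id}\x t_c$ on $S^1\x S$ and to the identity elsewhere. It preserves the pages, so it is isotopic to a contactomorphism. Therefore
\[ X_k=(I\x N)\cup_{\psi^k}W \]
is a Stein filling of $(Y,\xi)$ for every $k\in\Z$.

\begin{proposition} \label{diffeo}
The manifolds $X_k$ are all diffeomorphic to $C=X_0$, which is contractible.
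\end{proposition}

\begin{proof}
A knot exterior is a homology circle whose fundamental group is normally generated by the meridian. Hence $(I\x N)\cup h$ is contractible, and gluing on a copy of $I\x H$ along a meridian preserves contractibility.

Let $R=[3/2,7/2]\x[-1,1]\subset D$, and let $c'\subset I\x\Sigma$ be the graph over $\p R$ of the function $5/2-x$. The left side of $\p R$ lifts to $\Sigma_+$, the right side lifts to $\Sigma_-$, and the other two sides lift to $I\x\p D$. So $c'$ is a simple closed curve in $S$. It meets $\Sigma_+$ only in $\{x=3/2\}$ and $\Sigma_-$ only in $\{x=7/2\}$. Thus it is disjoint from $\gamma_+$, $\gamma_-$, $c$ and $x_0$.

On the annulus in $\Sigma$ between $c$ and $\p R$, choose a function which equals $1$ on $c$, equals $5/2-x$ on $\p R$, and has values in $(-1,1)$ elsewhere. Its graph is a properly embedded annulus in $I\x\Sigma$ with boundary $c\cup c'$, which misses each $I\x\p D_i$. Twisting along this annulus, in the appropriate direction, gives a diffeomorphism of $I\x\Sigma$ which restricts to $t_ct_{c'}^{-1}$ on $S$. Multiply it by $\mathrm{id}_{S^1}$ and extend by the identity to get a diffeomorphism $\Phi$ of $I\x N$.

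With $\phi=\mathrm{id}\x t_{c'}$ we have $\psi^k=\phi^k\circ\Phi^k$ on $\p(I\x N)$. The support of $\phi$ misses all three attaching circles, so $\phi$ extends over $W$ as a product. The maps $\Phi^k$ on $I\x N$ and $\phi^{-k}$ on $W$ fit together to give a diffeomorphism $X_k\to X_0$.
\end{proof}

Note that $c'$ crosses $\Gamma$. We show next that contactomorphisms essentially cannot move $\Gamma$.

% =====================================================================
\section{Contactomorphisms of the boundary} \label{Boundary}
% =====================================================================

\subsection{The torus decomposition and the Reeb flow}

The standard Legendrian unknot is an orbit of the free action of $SO(2)\subset U(2)$ on $S^3$. The quotient of this action is a sphere, with one dividing curve. So all three round handles in $W$ are attached equivariantly, as in Section~\ref{invariant}. It follows that $Y$ is the union along tori of the following pieces.
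\begin{itemize}
\item Twelve copies of $H$.
\item Two pieces $Q_\pm$, each the product of $S^1$ with the pair of pants enclosed by $\gamma_\pm$ in $\Sigma_\pm$.
\item A circle bundle $Q$, with fiber $v$, over the six-holed sphere $S_0\subset S$ lying outside $\gamma_+$ and $\gamma_-$. The handle $h$ has modified the bundle near $x_0$, but the dividing set is still $\Gamma$.
\item Two circle bundles $U'_\pm$ over four-holed spheres, with fibers $\Lambda_\pm$. The dividing set cuts each base into two pairs of pants.
\end{itemize}
The piece $U'_\pm$, together with its two adjacent copies of $H$, takes the place of $U_\pm$.

All pieces are irreducible with incompressible boundary. Each of the five circle bundles has a unique Seifert fibration up to isotopy, and the fibers of adjacent ones do not match. So this is the JSJ decomposition of $Y$, and the pieces are $\pi_1$-injective.

\begin{lemma} \label{reeb}
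There is a hypertight contact form for $\xi$ with the following properties.
\begin{enumerate}
\item Every Reeb orbit is contained in a single piece.
\item Every closed orbit in $Q$ projects to a point of $S_0$ or covers a curve parallel to $\Gamma$.
\item There is a lift $w\subset Q$ of $\Gamma$ such that the closed orbits in $Q$ which are homotopic to $w$ within $Q$ form a single Morse--Bott torus.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a contact form which agrees with the forms of Section~\ref{bundle} away from the attaching regions, and which is invariant on $Q$ and on $U'_\pm$. Its Reeb field is tangent to all the JSJ tori. This gives (1), since we will change the form only away from these tori. In each copy of $H$ the Reeb field is transverse to the fibration over $S^1$, so the closed orbits there are essential. The orbits in $Q_\pm$ are fibers.

Consider $U'_\pm$. Near the two adjacent copies of $H$ there are collars on which the moment map $p$ is constant and the orbits are fibers. Outside these collars, $p$ is constant along each boundary circle and $|p|$ increases toward the boundary. Rescale so that $p$ has a single saddle, and no other critical point, in the interior of each of the two remaining pairs of pants. A closed orbit then covers a fiber, or its projection covers a regular level circle. Such a circle is parallel to the boundary or to the dividing curve. So all closed orbits are essential.

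Finally consider $Q$. Outside an open annulus around $\Gamma$ we have $p=\pm\kappa$, and the orbits are fibers. Rescale so that $p$ is a submersion of this annulus onto $(-\kappa,\kappa)$, and write the form there as in \eqref{normalform}. Near each end, $q$ differs from the function chosen in Section~\ref{bundle} by an integer multiple of $p$. So $q''<0$ near the ends, and $q'\to\mp\infty$ as $p\to\pm\kappa$.

Because of these infinite slopes, there is a function $\tilde q$ which agrees with $q$ near the ends and satisfies $\tilde q''<0$ and $\tilde q(0)>0$. By concavity, $\tilde q-p\tilde q'\geq\tilde q(0)>0$. The graphs of $q$ and $\tilde q$ are thus both transverse to the rays from the origin. They agree near their ends, and both cross the positive vertical axis. So one graph is a radial rescaling of the other, and after rescaling the contact form we may assume $q=\tilde q$.

Now $q'$ is a diffeomorphism onto $\R$. Let $w$ be the $\theta$-circle. The closed orbits over the annulus represent the classes $mw+nv$ with $m>0$ and $n/m=-q'(p)$. They are essential, so the form is hypertight and (2) holds. In $\pi_1(Q)\cong\Z\x\pi_1(S_0)$ such a class is conjugate to $w$ only if $(m,n)=(1,0)$. This proves (3).
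\end{proof}

\subsection{Split diffeomorphisms}

Let us call a diffeomorphism of $Y$ \emph{split} if it is a product $f_+f_-f'$, where
\begin{itemize}
\item $f_\pm$ is an automorphism of the principal circle bundle $S^1\x\Sigma_\pm$, possibly moving the base, which is supported away from the boundary and from $U_\pm$;
\item $f'$ is supported in the interior of $U'_+\cup U'_-$.
\end{itemize}
Let $\mathcal G\subset\pi_0\mathrm{Diff}(Y)$ be the group of isotopy classes that contain a contactomorphism of $\xi$.

\begin{proposition} \label{split}
There is a subgroup $\mathcal G_0\subset\mathcal G$ of finite index, every element of which has a split representative.
\end{proposition}

\begin{proof}
By uniqueness of the JSJ decomposition, every mapping class has a representative that permutes the pieces. Let $\mathcal G_0$ consist of the classes of coorientation preserving contactomorphisms which preserve each piece and each JSJ torus, are isotopic to the identity on each copy of $H$, and act trivially on the homology of each JSJ torus.

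This subgroup has finite index. Indeed, $H$ has finite mapping class group, by Mostow rigidity and \cite{Wa}. On each of the four tori that do not bound a copy of $H$, a diffeomorphism preserves two distinct fiber slopes, so there are only finitely many possible actions on homology.

An element of $\mathcal G_0$ has a representative $f$ which is the identity on the copies of $H$ and near all the JSJ tori. After an isotopy relative to the boundary, $f$ is a bundle automorphism on each of $Q$, $Q_+$ and $Q_-$; see \cite{Wa} and \cite[Section 25]{Jo}. Let $g$ be the diffeomorphism of $S_0$ that it covers.

We claim that $g(\Gamma)$ is isotopic to $\Gamma$. Consider a loop in $Q$ whose projection to $S_0$ is essential and not peripheral. It is not conjugate in $\pi_1(Q)$ into a boundary subgroup, so it fixes exactly one vertex of the Bass--Serre tree of the JSJ decomposition. Therefore its roots in $\pi_1(Y)$ lie in $\pi_1(Q)$. Also, any loop that lies in a piece and is freely homotopic to it in $Y$ must lie in $Q$, and is freely homotopic to it in $Q$.

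This applies to both $w$ and $f(w)$. In particular $w$ is primitive, and $CH(Y,\xi,w)\neq0$ by Lemma~\ref{reeb} and Theorem~\ref{CH}(2). Since $f$ is isotopic to a contactomorphism, $CH(Y,\xi,f(w))\neq0$ as well. So $f(w)$ is freely homotopic to a closed Reeb orbit, and the homotopy can be taken in $Q$. By Lemma~\ref{reeb}(2), the simple closed curve $g(\Gamma)$ is homotopic to a multiple of $\Gamma$. This proves the claim.

Since $g$ fixes $\p S_0$, it is now isotopic to a product $g_+g_-$ with $g_\pm$ supported in the interior of $S_0\cap\Sigma_\pm$. Up to isotopy, $f|_Q$ differs from $(\mathrm{id}\x g_+)(\mathrm{id}\x g_-)$ by a gauge transformation that is trivial on the boundary. These are classified by $H^1(S_0,\p S_0)\cong H_1(S_0)$, which is generated by the boundary curves because $S_0$ is planar. So the gauge transformation can be supported in a collar of $\p Q$, which lies over $\Sigma_+\cup\Sigma_-$. The resulting representative is split.
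\end{proof}

% =====================================================================
\section{Diffeomorphic but inequivalent Stein fillings} \label{Distinguish}
% =====================================================================

\subsection{Main construction}

We now build a smooth cap for $Y$ which detects the size of $k$, no matter which split diffeomorphism is used to attach it.

\begin{proposition} \label{cap}
There is a compact $4$-manifold $P$ with $\p P=-Y$ such that, for every $k\in\Z$ and every split diffeomorphism $f$,
\[ X_k\cup_fP\cong E(2)_{K'}\,\#\,\Theta_+\,\#\,\Theta_- . \]
Here $\Theta_\pm$ are integral homology $4$-spheres, and $K'=K'(k,f)$ is a knot with
\begin{equation} \label{alex}
\Delta_{K'}(\tau)=1+(\tr A)\,(\tau-2+\tau^{-1})+(\det A)\,(\tau-2+\tau^{-1})^2
\end{equation}
for a symmetric integral $2\x2$ matrix $A$ whose off-diagonal entries are $\pm k$. Moreover, $P$ contains a fixed cusp neighborhood whose fiber corresponds to an elliptic fiber of $E(2)_{K'}$.
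\end{proposition}

\begin{proof}
Write $X^\circ=(I\x N)\cup h$. Since $\psi$ is the identity near the attaching circle of $h$, we have $X_k=X^\circ\cup_{\psi^k}W'$, where $W'$ is the cobordism given by the two copies of $I\x H$.

\smallskip
\emph{Step 1: A knot.} Place $D$ in the horizontal plane of $\R^3\subset S^3$. Let $L_1\cup L_2$ be the unlink formed by two round circles in the vertical plane $y=0$. A diameter of $L_1$ joins the centers of $D_1$ and $D_2$, and a diameter of $L_2$ joins those of $D_3$ and $D_4$. Let $O_1,O_2$ be tubular neighborhoods of $L_1,L_2$ meeting the horizontal plane in the disks $D_i$. In the complement of $O_1\cup O_2$, the curve $\gamma_+$ bounds a disk $B_+$ above the plane, passing over $O_2$. Likewise $\gamma_-$ bounds a disk $B_-$ below the plane, passing under $O_1$.

In $O_j$ take an annulus with core $L_j$ and plumb a small positive Hopf band to it. The boundary of this surface is a Whitehead double of $L_j$. We put its clasp below the plane for $j=1$ and above the plane for $j=2$. Join the two surfaces by a thin band which leaves $O_1$ at the top, enters $O_2$ at the bottom, and avoids $D\cup B_+\cup B_-$. The result is a genus two surface $G$, disjoint from $\Sigma$. Let $K=\p G$ and $Z=E(2)_K$.

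\smallskip
\emph{Step 2: An embedding of $X^\circ$ in $Z$.} We follow \cite[Section 2]{Go2}. The knot surgery is performed so that $S^1\x\{pt\}$ and the meridian of $K$ match the two standard vanishing cycles of $E(2)$. Each of these has twelve parallel copies, and all the copies bound disjoint vanishing disks of framing $-1$. We will use five of the disks.

Take a meridian disk of $O_j$ next to the clasp. It meets $K$ in the two endpoints of one hook of the clasp. Tubing along this hook gives a punctured torus $F_j\subset O_j\setminus K$. Consider the meridian of the tube and the loop running along the inside of the hook. These two curves meet once. Each is joined to a meridian of $K$ by an annulus whose interior misses $F_j$, and the two annuli leave $F_j$ on opposite sides.

Place the annuli at different points of $S^1$ and cap them off with vanishing disks. Ambient surgery on $S^1\x F_j$ along the two resulting disks has coefficients $+1$ and $-1$. As shown in \cite{Go2}, it produces a copy of $H$ in $Z$ with boundary $S^1\x\p F_j$, meridian $v$ and longitude $\p F_j$. This copy meets the part of $S^1\x(S^3\setminus\nu K)$ outside $O_1\cup O_2$ only in its boundary.

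Take two parallel copies of this $H$. Slide their boundaries, along the half of $\p O_j$ that surrounds the clasp, to $S^1\x\p D_{2j-1}$ and $S^1\x\p D_{2j}$. The figure-eight knot is invertible and amphichiral, so all sign changes of its meridian and longitude extend over $H$. Hence the four copies of $H$, together with $S^1\x\Sigma$, form a copy of $N$.

Thicken it to $I\x N$, with $I$ increasing upward along $\Sigma$. Reflecting the circle factor if necessary, we may assume that this embedding preserves orientation. Finally, join $x_0$ to $K$ by an arc that avoids everything chosen so far and ends on the connecting band. The product of $S^1$ with this arc, capped by a fifth vanishing disk, is the core of a $(-1)$-framed $2$-handle. This embeds $X^\circ$ in $Z$. Set
\[ P=\overline{W'}\cup(Z\setminus\Int X^\circ), \]
where $\overline{W'}$ is $W'$ with its orientation reversed. Two adjacent unused vanishing cycles give a cusp neighborhood in $P$.

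\smallskip
\emph{Step 3: The effect of regluing.} Let $f=f_+f_-f'$ be split. Then $X_k\cup_fP$ is obtained by cutting $Z$ along $\p X^\circ$, twisting by $\psi^k$, and inserting $W'\cup_f\overline{W'}$. The cobordism $W'$ is a product except over $U_\pm$. Over $U_\pm$ it is a relative homology cobordism $W_\pm$, because the meridian of $H$ carries the homology of $H$. So $X_k\cup_fP$ is obtained from $Z$ by two operations:
\begin{enumerate}
\item[(a)] Cut along three parallel copies of $S^1\x\Sigma$ and reglue, from bottom to top, by $f_-$, $\psi^k$ and $f_+$ (or their inverses, according to the direction of gluing). Call the result $Z'$.
\item[(b)] Replace the tubular neighborhood $I\x U_\pm$ of the torus $T_\pm$ by $R_\pm=W_\pm\cup_{f'}\overline{W_\pm}$. Here $T_+$ lies at the top level and $T_-$ at the bottom level.
\end{enumerate}

Operation (a) covers a regluing of $S^3$ along copies of $\Sigma$. Write the regluing maps as products of Dehn twists, performed at distinct levels. A twist along $d\subset\Sigma$ is a $\pm1$ surgery on $d$, and the surgery curves form an unlink. So the result is again $S^3$, and $K$ becomes a knot $K'$.

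The product $S^1\x(S^3\setminus\nu K)$ becomes a circle bundle over the exterior of $K'$, trivialized outside a thickening of $\Sigma$. Its relative Euler class is dual to a class that comes from $H_1(\Sigma)$. This class is zero in the knot exterior, since $\Sigma$ misses the Seifert surface $G$. So the bundle is trivial relative to the boundary, and $Z'\cong E(2)_{K'}$.

For (b), note that $T_+$ and $T_-$ bound the disjoint solid tori $S^1\x B_+$ and $S^1\x B_-$. These are unaffected by (a), because $B_+$ lies above the regluing, $B_-$ lies below it, and $f_\pm$ is the identity near $T_\pm$. Their cores are parallel to $v$, so they are null-homotopic in the complement of the cusp neighborhood. Hence the solid tori lie in disjoint $4$-balls in that complement.

Thus (b) forms a connected sum with the manifolds $\Theta_\pm=(S^4\setminus\nu T_\pm)\cup R_\pm$. In the Mayer--Vietoris map
\[ H_1(T^3)\to H_1(S^4\setminus\nu T_\pm)\oplus H_1(R_\pm)\cong\Z\oplus\Z^2, \]
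the meridian of $T_\pm$ projects to a generator of the first summand. The product push-offs of $v$ and $\gamma_\pm$ can be made disjoint from the solid torus, so they vanish in the first summand, and they form a basis of the second. The map is therefore an isomorphism and $H_1(\Theta_\pm)=0$. As $\Theta_\pm$ has Euler characteristic $2$, it is a homology sphere.

\smallskip
\emph{Step 4: The Alexander polynomial.} A twist along $d$ changes the linking number of two curves $a,b$ by $\pm\lk(a,d)\lk(b,d)$. If $d$ is disjoint from $\gamma_+$, then either it lies inside $\gamma_+$, or it encloses both or neither of $D_3$ and $D_4$. In the first case $\lk(L_1,d)=0$, and in the second $\lk(L_2,d)=0$. So $f_+$ does not change $\lk(L_1,L_2)$, and by symmetry neither does $f_-$. The curve $c$ links each $L_j$ once. Hence $\lk(L_1,L_2)=\pm k$ after regluing.

The cores of the Hopf bands do not link any of the twisting curves. In the basis of $H_1(G)$ formed by $L_1$, $L_2$ and these cores, the Seifert matrix of $K'$ is therefore, up to transposition,
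\[ \begin{pmatrix} A_0 & \mathbb I\\ 0&\epsilon\,\mathbb I\end{pmatrix}, \]
where $\epsilon=\pm1$ and $A_0$ is symmetric with off-diagonal entries $\pm k$. With $A=\epsilon A_0$ we get $\Delta_{K'}=\det(\mathbb I+(\tau-2+\tau^{-1})A)$, which is \eqref{alex}.
\end{proof}

The coefficients of $\tau^2$ and $\tau$ in \eqref{alex} are $\det A$ and $\tr A-4\det A$. Since $A$ is symmetric, $(\tr A)^2-4\det A\geq4k^2$. We conclude that
\begin{equation} \label{growth}
\inf_{f \text{ split}}\ \|\Delta_{K'(k,f)}\|\longrightarrow\infty \qquad\text{as } |k|\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Proposition~\ref{diffeo}, it suffices to show that each equivalence class contains $X_k$ for only finitely many $k$. Suppose instead that there are equivalences $e_k\colon X_k\to X_l$ for a fixed $l$ and infinitely many $k$.

Infinitely many of their boundary restrictions lie in one left coset of $\mathcal G_0$. Choose one such index $j$ and replace $e_k$ by $e_j^{-1}e_k\colon X_k\to X_j$. By Proposition~\ref{split}, after an isotopy these maps restrict to split diffeomorphisms $f_k$ of $Y$. Hence $X_k\cup_{f_k}P\cong X_j\cup P$. By Proposition~\ref{cap}, (SW1) and (SW3),
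\[ \|\Delta_{K'(k,f_k)}\|=\|\SW_{X_j\cup P}\| \]
for infinitely many $k$. This contradicts \eqref{growth}.
\end{proof}

\subsection{Further constructions}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The Stein domains $V\natural X_k$ all fill $\p V\#(Y,\xi)$ and are diffeomorphic to $V\natural\,C$. Their complex structures agree on the deformation retract $V$, so they are homotopic as almost complex structures. We show that each equivalence class contains only finitely many of them. The plan is to separate the prime summands of the boundary and then cap them off.

Let $(M_1,\zeta_1),\dots,(M_r,\zeta_r)$ be the irreducible summands of $\p V$, and let $s$ be the number of its $S^1\x S^2$ summands. Put $\widehat Y=Y\sqcup M_1\sqcup\dots\sqcup M_r$. Let $\Omega$ be the Weinstein cobordism from $\widehat Y$ to $\p V\#Y$ which has one $0$-handle, a $1$-handle joining it to each component of $\widehat Y$, and $s$ further $1$-handles attached to it. By Eliashberg's splitting theorem \cite[Section 16.2]{CE}, there are Stein fillings $V_i$ of $(M_i,\zeta_i)$ such that
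\[ V\natural X_k=(X_k\sqcup V_1\sqcup\dots\sqcup V_r)\cup\Omega . \]
Attaching the reversed cobordism $\overline\Omega$ gives the interior connected sum
\[ \widehat X_k=X_k\,\#\,V_1\,\#\cdots\#\,V_r\,\#\,s(S^1\x S^3), \qquad \p\widehat X_k=\widehat Y . \]

We claim that every contactomorphism of $\p V\#Y$ extends to a diffeomorphism of $\Omega$ which restricts to a contactomorphism of $\widehat Y$. Up to isotopy, it is a product of slides and of a diffeomorphism $f_0$ that preserves the union of the belt spheres of the $1$-handles \cite{Mc}. A slide drags one foot of a $1$-handle around a loop. It extends over $\Omega$ by a map which is the identity on $\widehat Y$. It also preserves the isotopy class of the contact structure, since a Darboux ball can be dragged by a contact isotopy.

So $f_0$ preserves this isotopy class too. It extends over $\Omega$ handle by handle. By Colin's theorem, the result of cutting a tight contact manifold along spheres and filling in standard balls depends, up to isotopy, only on the isotopy classes of the spheres and of the contact structure \cite{Co, DG}. Hence the diffeomorphism of $\widehat Y$ induced by $f_0$ is isotopic to a contactomorphism. This proves the claim.

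Now suppose that infinitely many $V\natural X_k$ are equivalent. By the claim and the coset argument in the proof of Theorem~\ref{mainthm}, there are diffeomorphisms $\widehat X_k\to\widehat X_j$, for a fixed $j$ and infinitely many $k$, which restrict to a split diffeomorphism $f_k$ of $Y$ and to a contactomorphism $f_{k,i}$ of each $M_i$.

Each $(M_i,\zeta_i)$ has a simply connected symplectic cap $P_i$ with $b^+>1$ which contains a Gompf nucleus, that is, a neighborhood of a cusp fiber and a sphere section \cite{EMM}. Let $\widehat P$ be the fiber sum of $P$ with $P_1,\dots,P_r$, along $r$ fibers of the cusp neighborhood in $P$ and one fiber of each nucleus. Attaching $\widehat P$ to $\widehat X_k$ by the maps $f_k$ and $f_{k,i}$ gives a closed manifold whose diffeomorphism type is independent of $k$.

This manifold is $Z_k\#(r+s)(S^1\x S^3)$, where $Z_k$ is the fiber sum of $X_k\cup_{f_k}P$ with the closed symplectic manifolds $V_i\cup_{f_{k,i}}P_i$. The latter are simply connected, because $\pi_1(M_i)\to\pi_1(V_i)$ is onto. The fibers of the nuclei have dual spheres, so $H_1(Z_k)=0$. By (SW4), the number $\|\SW_{Z_k}\|$ is independent of $k$. By Proposition~\ref{cap} and the other facts in Section~\ref{SWfacts}, $\SW_{Z_k}$ is the product of $\Delta_k=\Delta_{K'(k,f_k)}(\tau)$ with a non-zero integral Laurent polynomial.

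The Mahler measure $\mathfrak m$ is multiplicative, is at least $1$ on non-zero integral Laurent polynomials, and is at most $\|\cdot\|$. Since $\Delta_k$ is a monomial times a polynomial of degree at most $4$ in $\tau$, we obtain
\[ \|\Delta_k\|\leq 2^4\,\mathfrak m(\Delta_k)\leq 2^4\,\mathfrak m(\SW_{Z_k})\leq 2^4\,\|\SW_{Z_k}\| . \]
This again contradicts \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{large}]
Let $(M,\zeta)$ have Stein fillings $V(m)$ of unbounded Euler characteristic, as in \cite[Theorem 1.1]{BV}. The domains $V(m)\natural X_k$ all fill $(M,\zeta)\#(Y,\xi)$, and the proof of Theorem~\ref{thm2} applies for each $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{domains}]
We first embed $C$ in $\R^4$. A knot exterior has a handle decomposition realizing a Wirtinger presentation, with meridians $x_1,\dots,x_n$ as generators and relations $x_{i+1}=u_ix_iu_i^{-1}$ for $i<n$. Use such decompositions for $N$ and $H$ to build $I\x C$ from $5$-dimensional handles of index at most two.

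In this dimension, homotopic attaching circles are isotopic. So the handle $h$ cancels the $1$-handle $x_1$ of $N$, after which the relations cancel $x_2,\dots,x_n$ in turn. Each remaining round handle then cancels the $0$-handle and the first generator of its copy of $H$, and the other handles cancel as before. Thus $I\x C\cong B^5$. Hence $C$ embeds in $S^4$, and it has an orientation preserving embedding in $\CC^2$.

We now use the ambient form of Eliashberg's theorem \cite{Go1}, \cite[Chapter 13]{CE}. Suppose that a Stein domain is smoothly embedded in a complex surface, and that the two almost complex structures on it are homotopic. Then the embedding is isotopic to one onto a Stein domain whose boundary carries the same contact structure up to isotopy. As $C$ is contractible, the hypothesis holds for each of the Stein structures in Theorem~\ref{mainthm}.
\end{proof}

\subsection{Final remarks} \

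\smallskip
\noindent\textbf{The role of tori.} A closed irreducible atoroidal $3$-manifold has only finitely many tight contact structures up to isotopy \cite{CGH}. A $4$-manifold with such a boundary therefore has only finitely many Stein structures up to equivalence in our sense. So among irreducible boundaries, incompressible tori cannot be avoided in Theorem~\ref{mainthm}.

\smallskip
\noindent\textbf{Two questions.} The inequivalent Stein structures that we found on $C$ induce contact structures on $\p C$ which are isomorphic but not isotopic. Our method does not decide whether Stein structures inducing the very same contact structure can fail to be deformation equivalent under every diffeomorphism. Nor does it decide whether the completions of the $X_k$ are symplectomorphic, since a symplectomorphism of completions need not carry one boundary to the other.

\end{document}
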